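\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defin}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{problem}[teo]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\van}{\mathrm{van}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\End}{\operatorname{End}}
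\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ini}{\operatorname{in}}

\begin{document}

\title[Hodge loci of curves on a surface]
{The codimension of Hodge loci in linear systems of curves on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $L$ be a sufficiently positive line bundle on a smooth complex
  projective surface and let $g_L$ be the arithmetic genus of the
  curves in $|L|$. We prove that every family of smooth or nodal curves
  of codimension less than $g_L/300$ in $|L|$ has Zariski dense
  monodromy in the symplectic group of the vanishing cohomology. Hence
  the codimension of every component of the Hodge locus has the same
  order of growth as $\dim |L|$. We also show that a family along
  which a vanishing holomorphic differential has constant periods
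  misses a fixed fraction of the parameters of $|L|$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective surface with a very ample line
bundle $H$. Let $L$ be an ample line bundle and let $g_L$ be the
arithmetic genus of the curves in $|L|$. If $C$ is the normalization
of an integral curve in $|L|$, its \emph{vanishing cohomology}
$H^1_\van(C)$ is the orthogonal complement of $H^1(X,\QQ)$ in
$H^1(C,\QQ)$. It is the first cohomology of the abelian variety
$P(C):=\ker(JC\to \Alb X)^0$. The \emph{Hodge locus} of $|L|$ is the
set of smooth curves $C\in|L|$ for which the Mumford--Tate group of
$H^1_\van(C)$ is smaller than $\GSp(H^1_\van(C))$. It is a countable
union of algebraic subvarieties \cite{cdk}, and it contains all smooth
curves with $\End P(C)\supsetneq\ZZ$.

\begin{problem}
  \label{problema}
  How does the least codimension of a component of the Hodge locus
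  grow with $L$?
\end{problem}
(See \cite{bku} for the general theory of Hodge loci.)

For surfaces of degree $d\geq 4$ in $\PP^3$ the corresponding question
about divisor classes is answered by the explicit Noether--Lefschetz
theorem of Green and Voisin \cite{green,voisin}. The least codimension
is $d-3$, which is negligible compared with the dimension of the linear
system.

Less is known for curves. If $L$ is very ample, the monodromy of the
whole linear system is Zariski dense in the symplectic group
\cite[5.10]{weil1}, so the codimension is positive. See Ciliberto and
van der Geer \cite{cg} for the equality $\End P(C)=\ZZ$ for very
general $C$. Ciliberto, van der Geer and Teixidor i Bigas \cite{cgt}
proved that Jacobians of genus $g\geq 2$ with non-trivial endomorphisms
depend on at most $2g-2$ moduli. This does not help here, since
$\dim|L|$ is roughly $g_L$. For plane curves of degree $d$ one can use
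the Jacobian ring, but the resulting estimates are linear in $d$. For
instance Favale, Naranjo and Pirola \cite{fnp} showed that the
derivative of the period matrix along a non-trivial planar deformation
has rank at least $d-3$, and that this is sharp. We know of no
published lower bound in Problem \ref{problema} that grows faster than
linearly in $H\cdot L$, even for $X=\PP^2$.

We show that the answer is the opposite of the one for surfaces in
$\PP^3$. Call an integral curve in $X$ \emph{immersed} if its
normalization map has nowhere vanishing differential. Smooth curves
and integral nodal curves are immersed. The main result is the
following.

\begin{teo}
  \label{main1}
  There is a constant $c_0=c_0(X,H)$ with the following property. Let
  $L$ be ample with $L^2\geq c_0\,H\cdot L$. Let $Z\subset|L|$ be an
  irreducible subvariety whose general member is immersed, and assume
  that
  \begin{equation*}
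    \codim_{|L|} Z<\frac{g_L}{300}.
  \end{equation*}
  Then the monodromy of $H^1_\van(C)$ over a dense open subset of $Z$
  is Zariski dense in $\Sp(H^1_\van(C))$.
\end{teo}
See Theorem \ref{monodromia}. The hypothesis on $L$ holds for all large
multiples of any ample line bundle. No assumption is made on the
surface, or on the degree and the singularities of $Z$.

\begin{cor}
  \label{main2}
  Let $L$ be as in Theorem \ref{main1}.
  \begin{enumerate}
  \item Every irreducible component of the Hodge locus has codimension
    at least $g_L/300$ in $|L|$.
  \item Let $Z$ be any irreducible component of the Severi variety of
    integral curves in $|L|$ with $\delta<g_L/300$ nodes. Then for the
    very general member of $Z$ the abelian variety $P(C)$ is simple and
    $\End P(C)=\ZZ$.
  \end{enumerate}
\end{cor}

Since $\dim|L|=g_L+O(H\cdot L)$, part (1) settles Problem
\ref{problema} up to a constant factor: every component has codimension
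of order $L^2$. We do not determine the best constant. The examples of
Section \ref{sec:esempi} show that $1/300$ cannot be replaced by a
number larger than $1/2$.

If the monodromy is not dense, then, apart from an easy case, the
vanishing cohomology contains a proper flat subspace compatible with
the Hodge filtration. Small subspaces are excluded by our second
result. Here and below $e$ is the base of natural logarithms.

\begin{teo}
  \label{main3}
  Let $B\subset|L|$ be a germ of complex submanifold parametrizing
  smooth curves. Assume that some non-zero flat section of
  $H^1_\van(C_b)\otimes\C$ has type $(1,0)$ for every $b\in B$. Then
  \begin{equation*}
    \dim B\leq \frac{2}{e}\,g_L+O(H\cdot L),
  \end{equation*}
  where the implied constant depends only on $X$ and $H$.
\end{teo}
(See Theorem \ref{isoperiodico} for the version with singular curves.)
The analogous statement for Zariski tangent spaces is false, see Remark
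\ref{fermat}. The proof uses the integrability of the family. If $B$ is
too large, the differential descends along a suitable subfamily to a
closed rational $1$-form on $X$.

Large flat subspaces are excluded by an infinitesimal argument. The
codifferential of the period map is the multiplication of holomorphic
differentials. Hence a flat subspace with holomorphic part $V$ forces
many products to be conormal to $Z$. After tensoring with a high
symmetric power of $V^*$ these conditions become sections of a vector
bundle on $C$, and there are too many of them. Both arguments use an
estimate of Castelnuovo type for vector bundles, which is proved in
Section \ref{sec:fibrati}. The last section contains the examples.

\section{Immersed curves and their vector bundles}
\label{sec:fibrati}

Set $n:=H\cdot L$. The symbol $O(n)$ denotes a quantity whose absolute
value is at most $n$ times a constant depending only on $X$ and $H$.
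Since $kH\pm K_X$ is ample for some $k$, we have $K_X\cdot L=O(n)$. By
adjunction and the Hodge index theorem
\begin{equation}
  \label{numeri}
  g_L=\frac{L^2}{2}+O(n),\qquad \frac{g_L}{n}=O(n).
\end{equation}

Let $\nu:C\to X$ be the normalization of an immersed curve in $|L|$.
We write $g$ for the genus of $C$ and we always assume $g\geq 2$. The
normal sheaf $N$ is the line bundle defined by
\begin{equation}
  \label{normale}
  0\to T_C\to\nu^*T_X\to N\to 0.
\end{equation}
Set $R:=\nu^*K_X$, so that $K_C=N\otimes R$ and $\deg R=O(n)$. Since
$h^1(N)=h^0(R)$, Riemann--Roch gives
\begin{equation}
  \label{h0N}
  \deg N=2g+O(n),\qquad h^0(N)=g+O(n).
\end{equation}
As $L$ is ample, $\nu^*$ is injective on $H^1(X,\QQ)$, and
$H^1(C,\QQ)=H^1(X,\QQ)\oplus H^1_\van(C)$.

A \emph{family of immersed curves} consists of a connected locally
closed complex submanifold $B\subset|L|$ parametrizing immersed curves,
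a smooth proper family $\cC\to B$, and a holomorphic map $p:\cC\to X$
whose restriction to the fibre $C_b$ is the normalization of the curve
$b$. If $Z$ is as in Theorem \ref{main1}, a dense Zariski open subset
of $Z$ carries such a family, by generic smoothness of the normalized
universal curve. The characteristic map $T_bB\to H^0(C_b,N)$ is
injective, because its composition with $H^0(N)\subset H^0(\nu^*L)$ is,
up to sign, restriction to the curve. So we regard $T_bB$ as a subspace
of $H^0(N)$. If $\kappa\in H^1(T_C\otimes N^{-1})$ is the class of
\eqref{normale}, the Kodaira--Spencer class of $\xi\in T_bB$ is
$\kappa\xi$.

Now fix $C$ and set $\OO(1):=\nu^*H$. The sections of $H$ map $C$
birationally onto a curve of degree $n\geq3$. For a vector bundle $E$
on $C$ set
\begin{equation*}
  \Delta(E):=h^0(E)-h^0(E(-1)).
\end{equation*}
The next lemma is Castelnuovo's hyperplane section argument, applied to
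vector bundles.

\begin{lemma}
  \label{castelnuovo}
  If $E$ is globally generated of rank $r$, then
  \begin{equation*}
    h^0(E)+\frac{g}{n-1}\,\bigl(\Delta(E)-r\bigr)\leq\deg E+r.
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $\Gamma=x_1+\dots+x_n$ be a general hyperplane section. Then
  $\Delta(E)$ is the rank of $H^0(E)\to E|_\Gamma$. The monodromy group
  of $\Gamma$ is the full symmetric group \cite[Ch. III, \S1]{acgh}.
  Hence the rank of the restriction of $H^0(E)$ to a subset of $\Gamma$
  depends only on the cardinality of the subset. So the sections of $E$
  that vanish at any given $i-1$ points of $\Gamma$ span, at any other
  point of $\Gamma$, a space whose dimension $r_i$ depends only on $i$.
  We have
  \begin{equation*}
    r=r_1\geq r_2\geq\dots\geq r_n\geq0,\qquad \sum_i r_i=\Delta(E).
  \end{equation*}
  For $j\geq1$ set $\alpha_j:=\Delta(\OO(j))$. For the same reason any
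  $\alpha_j$ points of $\Gamma$ impose independent conditions on
  $H^0(\OO(j))$.

  Take a section of $\OO(j)$ that vanishes at $\min(i-1,\alpha_j-1)$ of
  the points $x_1,\dots,x_{i-1}$ and not at $x_i$. Multiply it by the
  sections of $E$ that vanish at the remaining ones. This shows that
  the sections of $E(j)$ vanishing at $x_1,\dots,x_{i-1}$ span at $x_i$
  a space of dimension at least $r_{\max(1,\,i-\alpha_j+1)}$. Since
  $r-r_i$ is non-decreasing in $i$, we get
  \begin{equation}
    \label{difetto}
    rn-\Delta(E(j))\leq\sum_{i=2}^{n-\alpha_j+1}(r-r_i)
    \leq\frac{n-\alpha_j}{n-1}\,\bigl(rn-\Delta(E)\bigr).
  \end{equation}
  The left hand side equals $h^1(E(j-1))-h^1(E(j))$, so its sum over
  $j\geq1$ is $h^1(E)$. In the same way $\sum_{j\geq1}(n-\alpha_j)=g$.
  Summing \eqref{difetto} over $j$ gives
  \begin{equation*}
    h^1(E)\leq rg-\frac{g}{n-1}\,\bigl(\Delta(E)-r\bigr).
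  \end{equation*}
  Now substitute $h^1(E)=h^0(E)-\deg E+r(g-1)$.
\end{proof}

Define
\begin{equation*}
  f(\mu):=\mu-g+g\,e^{-\mu/g}\quad\text{for }\mu\geq0,\qquad
  f(\mu):=0\quad\text{for }\mu\leq0.
\end{equation*}
The function $f$ is convex and of class $C^1$. Moreover
$0\leq f'\leq1$, the derivative $f'$ is $1/g$-Lipschitz, and
$f(\mu)+gf'(\mu)=\mu$ for $\mu\geq0$. Since $f(0)=f'(0)=0$, for
$x,y\geq0$ we have
\begin{equation}
  \label{effe}
  f(x)\leq\frac{x^2}{2g},\qquad
  0\leq f(x+y)-f(x)-f(y)\leq\frac{xy}{g}.
\end{equation}

By the \emph{slopes} of a bundle of rank $r$ we mean the $r$ numbers
obtained by listing the slope of each Harder--Narasimhan quotient as
many times as its rank.

\begin{prop}
  \label{stima}
  Set $A:=n+1+g/(n-1)$, so that $A=O(n)$. If $E$ is a vector bundle on
  $C$ with slopes $\mu_1,\dots,\mu_r$, then
  \begin{equation*}
    h^0(E)\leq\sum_{i=1}^r\bigl(f(\mu_i)+A\bigr).
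  \end{equation*}
\end{prop}
(For smooth plane curves a sharper estimate was proved by Feyzbakhsh
and Li \cite{fl}, using stability conditions.)
\begin{proof}
  Let $h(\mu)$ be the supremum of $h^0(E)/\rk E$ over the bundles whose
  slopes are all at most $\mu$. It is enough to prove that
  $h(\mu)\leq f(\mu)+A$. For $\mu<0$ we have $h(\mu)=0$. So let
  $\mu\geq0$ and assume by induction that the bound holds for $\mu-n$.

  Replacing a bundle by the subsheaf generated by its sections, we see
  that $h(\mu)$ can be computed using globally generated bundles only.
  Set $k:=g/(n-1)$. Lemma \ref{castelnuovo} yields
  \begin{equation*}
    (1+k)\,h(\mu)\leq k\,h(\mu-n)+k+\mu+1.
  \end{equation*}
  By convexity and since $kn\geq g$,
  \begin{equation*}
    kf(\mu-n)\leq kf(\mu)-gf'(\mu-n)\leq kf(\mu)-gf'(\mu)+n.
  \end{equation*}
  Using the inductive hypothesis and $\mu-gf'(\mu)=f(\mu)$ we conclude
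  that
  \begin{equation*}
    (1+k)\,h(\mu)\leq(1+k)f(\mu)+kA+n+k+1=(1+k)\bigl(f(\mu)+A\bigr).
    \qedhere
  \end{equation*}
\end{proof}

\section{Differentials with constant periods}
\label{sec:periodi}

In this section $\cC\to B$ is a family of immersed curves of genus $g$,
and $B$ is a polydisc of positive dimension. Then $p:\cC\to X$ is
submersive at the general point of each fibre. Fix two algebraically
independent rational functions on $X$ and denote by $y_1,y_2$ their
pull-backs to $\cC$.

Fix $b\in B$ and set $C:=C_b$, $T:=T_bB$. The image $M$ of the
evaluation map $T\otimes\OO_C\to N$ is a line bundle, and
$T\subset H^0(M)$. We call $\deg M$ the \emph{moving degree} of the
family at $b$. The next lemma is a quantitative form of the usual count
of meromorphic functions near a subvariety with ample normal bundle,
compare \cite[\S6]{hartshorne}.

\begin{lemma}
  \label{razionale}
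  Assume that the moving degree at $b$ is larger than $L^2/2$. Let
  $\varphi$ be a meromorphic function on $\cC$ with
  $d\varphi\wedge dy_1\wedge dy_2=0$. Then $\varphi$ is the pull-back
  of a rational function on $X$.
\end{lemma}
\begin{proof}
  The normal bundle of $C$ in $\cC$ is $C\times T$. A non-zero
  meromorphic section $\sigma$ of a line bundle $\mathcal F$ on $\cC$
  has an order $k\in\ZZ$ along $C$. It also has an initial form
  $\ini(\sigma)$, which is a rational section of $\mathcal F|_C$ over
  $C\times T$, homogeneous of degree $k$ along $T$. Initial forms are
  multiplicative. If $\sigma$ is holomorphic, then $k\geq0$ and
  $\ini(\sigma)\in H^0(C,\mathcal F)\otimes S^kT^*$. Let
  $s\in H^0(M)\otimes T^*$ be the evaluation map. It vanishes at no
  point of $C$.

  Assume that $\varphi$ does not come from $X$. Then for $j\geq1$ the
  space
  \begin{equation*}
    \Sigma_j:=p^*H^0(X,L^j)+\varphi\cdot p^*H^0(X,L^j)
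  \end{equation*}
  of meromorphic sections of $p^*L^j$ has dimension $2h^0(X,L^j)$.

  Let $\sigma\in\Sigma_j$ be non-zero of order $k$. We claim that
  $\ini(\sigma)=h_\sigma s^k$, where $h_\sigma$ is a rational section
  of $\nu^*L^j\otimes M^{-k}$ on $C$. Indeed, near a general point
  $x\in C$ the map $p$ is a submersion and $\varphi$ is constant along
  its fibres. So $\sigma$ is the pull-back of a meromorphic section
  defined near $p(x)$. Write this section as $F^k\sigma'$, where $F$ is
  a local equation of $\nu(C)$ and $\sigma'$ has neither a zero nor a
  pole along $\nu(C)$. The function $p^*F$ has order $1$, and its
  initial form is $s$ times a factor depending only on the point of
  $C$. This proves the claim.

  Let $\sigma_0$ be the canonical section of the line bundle of the
  polar divisor of $\varphi$. Let $k_0$ be its order along $C$, and let
  $D_0$ be the divisor of common zeros of the coefficients of
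  $\ini(\sigma_0)$. The section $\sigma_0\sigma$ is holomorphic. Hence
  $k\geq-k_0$ and $\ini(\sigma_0)\,h_\sigma s^k$ has holomorphic
  coefficients. By Gauss' lemma at each point of $C$ we get
  \begin{equation*}
    h_\sigma\in H^0\bigl(C,\nu^*L^j\otimes M^{-k}(D_0)\bigr).
  \end{equation*}
  Filtering $\Sigma_j$ by the order along $C$ we obtain
  \begin{equation*}
    2h^0(X,L^j)\leq\sum_{k\geq-k_0}
    \max\bigl(0,\;jL^2-k\deg M+\deg D_0+1\bigr).
  \end{equation*}
  Divide by $j^2$ and let $j\to\infty$. The result is
  $L^2\leq(L^2)^2/(2\deg M)$, contrary to the assumption.
\end{proof}

For the rest of the section assume that $\omega$ is a non-zero flat
section of $H^1_\van(C_b)\otimes\C$ which is represented on every fibre
by a holomorphic form $\omega_b$. Integrate $\omega_b$ along the
fibres, starting from a holomorphic section of $\cC\to B$, which exists
after shrinking $B$. This gives a multivalued holomorphic function $z$
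on $\cC$. Since the periods are constant, $\Omega:=dz$ is a closed
holomorphic $1$-form on $\cC$. It restricts to $\omega_b$ on $C_b$.

On $C=C_b$ consider the rank $2$ bundle
\begin{equation*}
  \cE_b:=\operatorname{coker}\bigl((d\nu,\omega_b):
  T_C\to\nu^*T_X\oplus\OO_C\bigr).
\end{equation*}
It is an extension of $N$ by $\OO_C$. The map
$(dp,\Omega):T_\cC|_C\to\nu^*T_X\oplus\OO_C$ induces a linear map
\begin{equation*}
  T_bB\to H^0(\cE_b),\qquad\xi\mapsto v_\xi.
\end{equation*}
The section $v_\xi$ lifts $\xi\in H^0(N)$, so this map is injective.

\begin{prop}
  \label{rangouno}
  Assume that for every $b\in B$ and every $x\in C_b$ the vectors
  $v_\xi(x)$, $\xi\in T_bB$, span a space of dimension at most $1$.
  Then $\dim B\leq f(L^2/2)+A$.
\end{prop}
\begin{proof}
  By Proposition \ref{stima} it is enough to show that the moving
  degree at a point of $B$ is at most $L^2/2$. Suppose that it is
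  larger.

  By assumption $(dp,\Omega)$ has rank at most $2$ everywhere, so
  $\Omega\wedge dy_1\wedge dy_2=0$. Hence
  $\Omega=\varphi_1dy_1+\varphi_2dy_2$ with $\varphi_1,\varphi_2$
  meromorphic on $\cC$. Since $\Omega$ is closed,
  $d\varphi_i\wedge dy_1\wedge dy_2=0$. By Lemma \ref{razionale} we
  have $\Omega=p^*\eta$ for a closed rational $1$-form $\eta$ on $X$.

  Let $Y$ be the polar locus of $\eta$. Choose a fibre $C=C_b$ whose
  image is not contained in $Y$, and set $C^0:=C-\nu^{-1}(Y)$. The map
  \begin{equation*}
    \nu^*:H^1(X-Y,\C)\to H^1(C^0,\C)
  \end{equation*}
  sends $[\eta]$ to $\omega$, which lies in
  $W_1H^1(C^0,\C)=H^1(C,\C)$. Morphisms of mixed Hodge structures are
  strict for the weight filtration, and $W_1H^1(X-Y,\C)$ is the image
  of $H^1(X,\C)$ \cite[2.3.5, 3.2.17]{hodge2}. Therefore
  $\omega\in H^1(X,\C)$. This is impossible, because $\omega$ is a
  non-zero vanishing class.
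\end{proof}

From now on set $\eps:=1/290$.

\begin{teo}
  \label{isoperiodico}
  Let $B$ be a family of immersed curves of genus $g$, with
  $g_L\leq(1+\eps)g$. Assume that a non-zero flat section of
  $H^1_\van(C_b)\otimes\C$ has type $(1,0)$ for every $b\in B$. Then
  \begin{equation*}
    \dim B\leq\frac{2}{e}\,g+O(n).
  \end{equation*}
\end{teo}
\begin{proof}
  We may assume that $B$ is a polydisc of positive dimension. Recall
  that $\dim B\leq h^0(\cE_b)$ and $\deg\cE_b=2g+O(n)$ for every $b$.
  If some $\cE_b$ is semistable, Proposition \ref{stima} gives
  $\dim B\leq2f(g)+O(n)=2g/e+O(n)$. So assume that each $\cE_b$ is
  unstable, with Harder--Narasimhan sequence
  \begin{equation*}
    0\to M_b\to\cE_b\to Q_b\to0.
  \end{equation*}

  Suppose first that $u:=\deg Q_b/g\geq2/3$ for some $b$. The line
  bundle $K_C\otimes M_b^{-1}$ has degree $ug+O(n)$. By Riemann--Roch
  and Proposition \ref{stima}
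  \begin{equation*}
    h^0(M_b)\leq g-ug+f(ug)+O(n),\qquad h^0(Q_b)\leq f(ug)+O(n).
  \end{equation*}
  Hence $\dim B\leq g\,(u-1+2e^{-u})+O(n)$, where
  $2/3\leq u\leq1+O(n)/g$. The function $u-1+2e^{-u}$ is convex and
  $1$-Lipschitz for $u\geq0$. It equals $2/e$ at $u=1$, and it is less
  than $0.7<2/e$ at $u=2/3$. The theorem follows in this case.

  Suppose now that $\deg Q_b<2g/3$ for every $b$, and set
  $\rho:=\lceil f(2g/3)+A\rceil$. Then $h^0(Q_b)\leq\rho$ for every
  $b$. For a point $\mathbf x=(b,x_1,\dots,x_\rho)$ of the $\rho$-fold
  fibre product $\cC^\rho$ over $B$, set
  \begin{equation*}
    T(\mathbf x):=\{\xi\in T_bB:\ v_\xi(x_1)=\dots=v_\xi(x_\rho)=0\}.
  \end{equation*}
  If $x_1,\dots,x_\rho$ are general in $C_b$, no non-zero section of
  $Q_b$ vanishes at all of them. Then $v_\xi\in H^0(M_b)$ for every
  $\xi\in T(\mathbf x)$, and therefore
  \begin{equation}
    \label{cuneo}
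    v_\xi\wedge v_{\xi'}=0\qquad\text{for all }\xi,\xi'\in T(\mathbf x).
  \end{equation}
  The spaces $T(\mathbf x)$ form a vector bundle on the open subset of
  $\cC^\rho$ where their dimension is minimal. By continuity
  \eqref{cuneo} holds on the whole of this open set.

  On a small ball in this open set choose branches of $z$ and consider
  the map
  \begin{equation*}
    \Psi(\mathbf x):=\bigl(p(x_i),z(x_i)\bigr)_{i=1,\dots,\rho}
    \in(X\times\C)^\rho.
  \end{equation*}
  A vector $\xi\in T_bB$ lifts to a vector of $T_{x_i}\cC$ killed by
  $(dp,\Omega)$ if and only if $v_\xi(x_i)=0$, and the lift is then
  unique. So $\ker d\Psi_{\mathbf x}$ projects isomorphically onto
  $T(\mathbf x)$. Thus $\Psi$ has constant rank. A small piece of a
  fibre of $\Psi$ projects isomorphically onto a submanifold
  $B'\subset B$, whose tangent spaces are of the form $T(\mathbf x)$.
  In particular $\dim B'\geq\dim B-2\rho$.

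  By \eqref{cuneo} either $B'$ is a point or Proposition \ref{rangouno}
  applies to it. By \eqref{numeri} we have $L^2/2\leq(1+\eps)g+O(n)$,
  so $f(L^2/2)\leq g/e+\eps g+O(n)$. Finally
  $2f(2g/3)=2(e^{-2/3}-1/3)g<0.361\,g$. Hence
  \begin{equation*}
    \dim B\leq\Bigl(0.361+\eps+\frac1e\Bigr)g+O(n),
  \end{equation*}
  and $0.361+\eps<1/e$.
\end{proof}

For smooth curves $g=g_L$, so this proves Theorem \ref{main3}.

\section{Flat subspaces and monodromy}
\label{sec:monodromia}

Let $B$ be a simply connected family of immersed curves of genus $g$.
By parallel transport we identify all the spaces
$H^1_\van(C_b)\otimes\C$ with a single vector space $\HH$. Let
$F_b\subset\HH$ be the subspace of classes of type $(1,0)$ on $C_b$.

\begin{defin}
  A \emph{flat subspace of type $(a,a')$} is a subspace
  $\HH_1\subset\HH$ of dimension $a+a'$ such that
  $\dim(\HH_1\cap F_b)=a$ for every $b\in B$.
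\end{defin}

\begin{lemma}
  \label{piccolo}
  Assume that $g_L\leq(1+\eps)g$ and that there is a flat subspace of
  type $(a,a')$ with $a>0$. Then $\dim B\leq a'+2g/e+O(n)$.
\end{lemma}
\begin{proof}
  Fix $b_0\in B$ and a non-zero $\omega\in\HH_1\cap F_{b_0}$. The set
  of $b$ such that $\omega\in F_b$ is the zero locus of a holomorphic
  section of the rank $a'$ bundle with fibres $\HH_1/(\HH_1\cap F_b)$.
  It is non-empty, so it contains a submanifold of dimension at least
  $\dim B-a'$. Apply Theorem \ref{isoperiodico} to this submanifold.
\end{proof}

This lemma says nothing when $a'$ is close to $g/2$. That range is
covered by the following infinitesimal estimate.

\begin{prop}
  \label{grande}
  Assume that there is a flat subspace of type $(a,a')$ with $a\geq2$.
  Fix $b\in B$ and set $w:=h^0(C_b,N)-\dim B$. Then there is
  $x\in[0,2g]$ such that
  \begin{equation}
    \label{prima}
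    a\leq f(2g-x)+O(n)
  \end{equation}
  and such that, for every integer $m\geq1$, setting
  $\lambda:=m/(a-1)$,
  \begin{equation}
    \label{seconda}
    g\leq a'+f(x)+4\lambda g+
    \Bigl(1+\frac1\lambda\Bigr)\bigl(w+O(n)\bigr).
  \end{equation}
\end{prop}
\begin{proof}
  Set $C:=C_b$ and $V:=\HH_1\cap F_b\subset H^0(K_C)$. Let
  $V'\subset H^1(\OO_C)$ be the image of $\HH_1$, and let
  $U\subset H^0(K_C)$ be the annihilator of $V'$. Then $\dim U=g-a'$.
  Let $W\subset H^1(R)=H^0(N)^*$ be the annihilator of $T_bB$, so that
  $\dim W=w$.

  The derivative of $F_b$ in the direction $\xi\in T_bB$ is cup product
  with $\kappa\xi$. The spaces $\HH_1\cap F_b$ form a holomorphic
  subbundle of the constant bundle $\HH_1$, so
  $\kappa\xi\cdot V\subset V'$. Hence $\kappa\xi uv=0$ in $H^1(K_C)$
  for all $u\in U$ and $v\in V$. In other words
  \begin{equation}
    \label{prodotti}
    \kappa\cdot U\cdot V\subset W.
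  \end{equation}

  \smallskip\noindent\emph{Step 1: a bundle with many sections.}
  Write $S^k:=S^kV^*$ and $s_k:=\dim S^k$. Then
  $s_m=s_{m-1}(1+1/\lambda)$. Let $v_1,\dots,v_a$ be a basis of $V$,
  and regard $\tau:=\sum_i v_i^*\otimes v_i$ as a map
  $T_C\to V^*\otimes\OO_C$. Tensor \eqref{normale} with
  $S^{m-1}\otimes R$, and push the result out along multiplication by
  $\tau$,
  \begin{equation*}
    S^{m-1}\otimes T_C\otimes R\to S^m\otimes R.
  \end{equation*}
  We get an extension
  \begin{equation*}
    0\to S^m\otimes R\to\cG\to S^{m-1}\otimes K_C\to0.
  \end{equation*}
  Its coboundary sends $\sigma\otimes u$ to
  $\sum_i(\sigma v_i^*)\otimes\kappa uv_i$. By \eqref{prodotti} it maps
  $S^{m-1}\otimes U$ into $S^m\otimes W$. Therefore
  \begin{equation}
    \label{sotto}
    \frac{h^0(\cG)}{s_{m-1}}\geq g-a'-\Bigl(1+\frac1\lambda\Bigr)w.
  \end{equation}

  \smallskip\noindent\emph{Step 2: a second filtration of $\cG$.}
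  Let $D$ be the base divisor of $V$. The map $\tau$ extends to an
  embedding of $T_C(D)$ as a subbundle of $V^*\otimes\OO_C$. Let $\cN$
  be the quotient bundle. It is globally generated of rank $r:=a-1$, so
  its slopes $\mu_1,\dots,\mu_r$ are non-negative. Moreover
  \begin{equation}
    \label{somma}
    \deg D+\sum_i\mu_i=2g-2.
  \end{equation}
  Let $\cT$ be the rank $2$ bundle obtained by pushing out
  \eqref{normale} along $T_C\to T_C(D)$. The cokernel of
  $S^{m-1}\otimes T_C(D)\to S^m\otimes\OO_C$ is $S^m\cN$. Performing
  the push-out of Step 1 in two stages we get
  \begin{equation}
    \label{filtro}
    0\to S^{m-1}\otimes\cT\otimes R\to\cG\to S^m\cN\otimes R\to0.
  \end{equation}

  The bundle $\cT$ contains $\nu^*T_X$ as a subsheaf of the same rank,
  and a fixed twist of $T_X$ by a power of $H$ is globally generated.
  So both slopes of $\cT\otimes R$ are bounded below by $-O(n)$. Their
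  sum is $\deg D+O(n)$. Proposition \ref{stima} and \eqref{effe} give
  \begin{equation}
    \label{sopra1}
    h^0(\cT\otimes R)\leq f(\deg D)+O(n).
  \end{equation}

  \smallskip\noindent\emph{Step 3: sections of the symmetric power.}
  Tensor products and symmetric powers of semistable bundles on a
  complex curve are semistable \cite[\S6.4]{lazarsfeld}. Hence $S^m\cN$
  has a filtration with semistable quotients whose slopes, counted with
  multiplicity, are the numbers $\sum_ik_i\mu_i$. Here
  $(k_1,\dots,k_r)$ ranges over the $r$-tuples of non-negative integers
  with sum $m$. There are $s_{m-1}/\lambda$ such tuples. By repeated
  use of \eqref{effe}
  \begin{equation*}
    f\Bigl(\sum_ik_i\mu_i\Bigr)\leq\sum_ik_if(\mu_i)+
    \frac1g\Bigl(\sum_{i<j}k_ik_j\mu_i\mu_j+
    \sum_i\binom{k_i}{2}\mu_i^2\Bigr).
  \end{equation*}
  We average this inequality over all tuples. The average of $k_i$ is
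  $m/r=\lambda$. The sum of $k_ik_j$, for $i\neq j$, and the sum of
  $\binom{k_i}{2}$ are both equal to the coefficient of $t^m$ in
  $t^2/(1-t)^{r+2}$. So both averages equal
  \begin{equation*}
    \frac{m(m-1)}{r(r+1)}\leq\lambda^2.
  \end{equation*}
  By \eqref{somma} we have $\sum_{i\leq j}\mu_i\mu_j\leq4g^2$. Twisting
  by $R$ changes each slope by $O(n)$. Thus Proposition \ref{stima}
  gives
  \begin{equation}
    \label{sopra2}
    \frac{h^0(S^m\cN\otimes R)}{s_{m-1}}\leq
    \sum_if(\mu_i)+4\lambda g+\frac{O(n)}{\lambda}.
  \end{equation}

  Set
  \begin{equation*}
    x:=\deg D+\sum_{\mu_i>n}\mu_i.
  \end{equation*}
  By \eqref{effe} and \eqref{somma} the slopes $\mu_i\leq n$ contribute
  at most $n$ to $\sum_if(\mu_i)$. Since $f$ is superadditive,
  \begin{equation*}
    f(\deg D)+\sum_if(\mu_i)\leq f(x)+n.
  \end{equation*}
  Combining this with \eqref{sotto}, \eqref{filtro}, \eqref{sopra1} and
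  \eqref{sopra2} we get \eqref{seconda}.

  \smallskip\noindent\emph{Step 4: proof of \eqref{prima}.}
  Let $\cN'\subset\cN$ be the term of the Harder--Narasimhan filtration
  formed by the slopes larger than $n$. Its rank $r'$ is at most
  $2g/n=O(n)$. Let $E$ be the dual of the preimage of $\cN'$ in
  $V^*\otimes\OO_C$. Then $E$ has rank $r'+1$ and degree $2g-2-x$, and
  it is generated by $V$. The map $V\to H^0(E)$ is injective, since its
  composition with $H^0(E)\to H^0(K_C(-D))$ is the inclusion.

  As $C$ is a curve, $r'$ general elements of $V$ are linearly
  independent in every fibre of $E$. They give an exact sequence
  \begin{equation*}
    0\to\OO_C^{\oplus r'}\to E\to\det E\to0.
  \end{equation*}
  Hence $a-r'\leq h^0(\det E)\leq f(2g-x)+A$.
\end{proof}

\begin{teo}
  \label{nessuno}
  There is $c_1=c_1(X,H)$ with the following property. Assume that
  \begin{equation}
    \label{ipotesi}
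    g\geq c_1n,\qquad g_L\leq(1+\eps)g,\qquad\dim B\geq(1-\eps)g.
  \end{equation}
  Then there is no non-zero flat subspace of type $(a,a')$ with
  $a'\leq a$ and $a'\leq g/2$.
\end{teo}
\begin{proof}
  Suppose that there is one. Then $a>0$, and Lemma \ref{piccolo} gives
  \begin{equation*}
    a\geq a'\geq(1-\eps-2/e)\,g-O(n)\geq0.26\,g-O(n).
  \end{equation*}
  For $c_1$ large Proposition \ref{grande} applies, and \eqref{prima}
  gives $f(2g-x)>g/4$. On the other hand
  $f(0.8\,g)=(e^{-0.8}-0.2)\,g<g/4$. Hence $x<1.2\,g$.

  We claim that
  \begin{equation}
    \label{trequarti}
    a'+f(x)\leq0.751\,g+O(n).
  \end{equation}
  If $x\leq0.8\,g$, the left hand side is at most $g/2+g/4$. If
  $0.8\,g\leq x\leq1.2\,g$, we use $a'\leq a$ and \eqref{prima}. By
  convexity
  \begin{equation*}
    f(2g-x)+f(x)=g\bigl(e^{-x/g}+e^{x/g-2}\bigr)
    \leq g\bigl(e^{-0.8}+e^{-1.2}\bigr)<0.751\,g.
  \end{equation*}
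  This proves \eqref{trequarti}.

  Now take $m:=\lceil(a-1)/32\rceil$. Then $1+1/\lambda\leq33$. Since
  $a\geq g/4$, we also have $4\lambda g\leq g/8+O(n)$. By \eqref{h0N}
  and \eqref{ipotesi}, $w\leq\eps g+O(n)$. So \eqref{seconda} and
  \eqref{trequarti} yield
  \begin{equation*}
    g\leq\Bigl(0.751+0.125+\frac{33}{290}\Bigr)g+O(n)\leq0.99\,g+O(n).
  \end{equation*}
  This is false if $c_1$ is large enough.
\end{proof}

To pass from flat subspaces to monodromy we need some standard facts.
Consider a polarized integral variation of Hodge structure of type
$(1,0)+(0,1)$ on a smooth connected algebraic variety. Let $G$ be the
identity component of the Zariski closure of its monodromy group.
\begin{enumerate}
\item[(i)] The group $G$ is semisimple \cite[4.2.9]{hodge2}. At a very
  general point it is a normal subgroup of the Mumford--Tate group
  \cite[Thm. 1]{andre}.
\item[(ii)] On the universal cover of the base, the Hodge filtrations
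  lie in a single orbit of $G(\C)$ \cite[\S3]{moonen}.
\item[(iii)] Let a simple complex Lie algebra act irreducibly on a
  vector space, and assume that some semisimple element acts with
  exactly two eigenvalues. Then the representation is an exterior power
  of the standard representation of $\mathfrak{sl}_k$, or the standard
  representation of $\mathfrak{sp}_{2k}$ or $\mathfrak{so}_{2k}$, or a
  spin or half-spin representation. See \cite[\S3]{serre} and
  \cite[\S1.3]{shimura}.
\end{enumerate}

\begin{teo}
  \label{monodromia}
  There is $c_0=c_0(X,H)$ with the following property. Assume that
  $L^2\geq c_0n$. Let $Z\subset|L|$ be an irreducible subvariety of
  codimension less than $g_L/300$ whose general member is immersed.
  Then the group $G$ associated with $H^1_\van$ over a dense open
  subset of $Z$ is the full symplectic group.
\end{teo}
\begin{proof}
  Replace $Z$ by a dense open subset carrying a family of immersed
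  curves, say of genus $g$. Since $L$ is effective,
  $h^2(X,L)\leq h^0(X,K_X)$. So Riemann--Roch on $X$ gives
  $\dim|L|\geq g_L-O(n)$. Together with \eqref{h0N} this yields
  \begin{equation*}
    \frac{299}{300}\,g_L-O(n)\leq\dim Z\leq g+O(n),\qquad g\leq g_L.
  \end{equation*}
  Let $B$ be a small ball around a very general point $b_0\in Z$. If
  $c_0$ is large, then $B$ satisfies \eqref{ipotesi}, and $n/g$ is as
  small as we wish.

  Let $\lieg$ be the Lie algebra of $G(\C)$. Let $\pi\in\End\HH$ be the
  projector onto $F_{b_0}$ with kernel $\overline{F}_{b_0}$. By (i) the
  algebra $\lieg$ is semisimple and $[\pi,\lieg]\subset\lieg$. Hence
  $\pi=\pi_0+\pi_1$, where $\pi_1\in\lieg$ and $\pi_0$ commutes with
  $\lieg$. The element $\pi_1$ is semisimple, because its adjoint
  action on $\lieg$ is that of $\pi$. It commutes with $\pi$, so
  $\pi_0$ is semisimple too.

  Assume first that $\HH$ is a reducible $\lieg$-module. Then it has a
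  non-trivial direct sum decomposition which is stable under $\lieg$
  and $\pi$. Indeed, if $\pi_0$ is not a scalar we can use its
  eigenspaces, and otherwise any decomposition into $\lieg$-modules
  will do. Choose a non-zero summand $\HH_1$ of dimension at most $g$.
  By (ii) it is a flat subspace, say of type $(a,a')$. Since it is
  stable under $\pi$, its complex conjugate is a flat subspace of type
  $(a',a)$. One of the two contradicts Theorem \ref{nessuno}.

  So $\HH$ is irreducible and $\pi_0$ is a scalar. Assume that $\lieg$
  is not simple. Then $\HH$ is a tensor product of non-trivial
  representations of the simple factors of $\lieg$. As $\pi_1$ has
  exactly two eigenvalues, it lies in a single factor. Accordingly we
  write $\HH=\HH'\otimes\HH''$, with $\dim\HH''\geq2$ and
  $F_{b_0}=F'_{b_0}\otimes\HH''$. By (ii) every $F_b$ has the form
  $F'_b\otimes\HH''$. If $\ell\subset\HH''$ is a line, then
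  $\HH'\otimes\ell$ is a flat subspace of type $(a,a)$ with
  $0<a\leq g/2$. This again contradicts Theorem \ref{nessuno}.

  Hence $\lieg$ is simple and (iii) applies. Suppose that $G$ is not
  the full symplectic group. Since $\HH$ is symplectic, it is then a
  middle exterior power, a spin representation or a half-spin
  representation. In each case $\dim\HH$ grows exponentially with the
  rank of $\lieg$. So $\dim G$ is at most a constant times
  $(\log 2g)^2$, which is $O(n)$ by \eqref{numeri}. By (ii) the map
  $b\mapsto F_b$ is constant on a submanifold of $B$ of dimension at
  least $(1-\eps)g-O(n)$. Since $1-\eps>2/e$, this contradicts Theorem
  \ref{isoperiodico}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main2}]
  Let $Z$ be as in Theorem \ref{monodromia}. By (i) the Mumford--Tate
  group at a very general point of $Z$ is $\GSp(H^1_\van(C))$. So $Z$
  is not contained in the Hodge locus, which proves (1). Moreover
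  $\End P(C)=\ZZ$ at such a point, and in particular $P(C)$ is simple.
  Near a curve with $\delta$ nodes the Severi variety is defined by
  $\delta$ equations, one for each node. Hence all its components have
  codimension at most $\delta$, and (2) follows.
\end{proof}

For isogeny factors of small dimension the constant is much better.

\begin{cor}
  \label{fattori}
  Let $Z\subset|L|$ be an irreducible variety of smooth curves. Assume
  that, for the very general member, $P(C)$ contains an abelian
  subvariety of dimension $a>0$. Then
  \begin{equation*}
    \codim_{|L|}Z\geq\Bigl(1-\frac2e\Bigr)g_L-a-O(n).
  \end{equation*}
\end{cor}
\begin{proof}
  By (i) the corresponding Hodge substructure at a very general point
  is stable under $G$. By (ii) it is a flat subspace of type $(a,a)$.
  Now use Lemma \ref{piccolo} and $\dim|L|\geq g_L-O(n)$.
\end{proof}

\section{Some families of plane curves}
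\label{sec:esempi}

We test the constants in Theorems \ref{main1} and \ref{main3} on
$X=\PP^2$ and $L=\OO(d)$. Here $n=d$ and $g=(d-1)(d-2)/2$. We denote by
$S_k$ the space of forms of degree $k$ in $x,y,z$.

\begin{prop}
  \leavevmode
  \begin{enumerate}
  \item For $d\geq4$ the Hodge locus has a component of codimension at
    most $g/2+O(d)$.
  \item If $6$ divides $d$, there is a family as in Theorem \ref{main3}
    of dimension $7g/18+O(d)$.
  \end{enumerate}
\end{prop}
\begin{proof}
  (1) The forms that are even in $x$ make up a subspace of $S_d$ of
  codimension $\lfloor(d+1)^2/4\rfloor=g/2+O(d)$. The only possible
  base point of this system is $[1:0:0]$, for $d$ odd, and there the
  member $x^{d-1}y$ is smooth. So the general member is smooth by
  Bertini's theorem. The involution $x\mapsto-x$ acts on
  $H^0(K_C)\cong S_{d-3}$ with both eigenvalues $\pm1$. Hence $JC$ is
  not simple.

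  (2) Write $d=6k$. Let $F_1,F_2,F_3$ be general forms of degrees
  $3k,2k,k$. They have no common zero, so by Bertini's theorem the
  curve
  \begin{equation*}
    F_1^2+F_2^3+F_3^6=0
  \end{equation*}
  is smooth. The three forms define a finite map from $\PP^2$ to the
  weighted plane $\PP(3,2,1)$. It sends our curve onto the elliptic
  curve $t_1^2+t_2^3+t_3^6=0$, which does not depend on the $F_i$. The
  pull-back of a holomorphic differential on this elliptic curve has
  locally constant periods.

  The differential of $(F_1,F_2,F_3)\mapsto F_1^2+F_2^3+F_3^6$ is
  injective, because the syzygies of the regular sequence
  $F_1,F_2^2,F_3^5$ start in degree $7k$. So the family has dimension
  $(9+4+1)k^2/2+O(k)=7g/18+O(d)$.
\end{proof}

Thus the best constant in Theorem \ref{main1} lies between $1/300$ and
$1/2$. The best constant in Theorem \ref{main3} lies between $7/18$ and
$2/e$.

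\begin{remark}
  \label{fermat}
  Theorem \ref{main3} cannot be proved by bounding Zariski tangent
  spaces at arbitrary points. For a smooth plane curve, the derivative
  of the period map in the direction $\xi\in S_d$ is multiplication by
  $\xi$ in the Jacobian ring. For the Fermat curve this ring is
  $\C[x,y,z]/(x^{d-1},y^{d-1},z^{d-1})$. The differential $\omega$
  corresponding to $x^{d-3}$ is killed by $x^2S_{d-2}$, which has
  codimension $2d+1$ in $S_d$. So the locus where the class of $\omega$
  remains of type $(1,0)$ has a Zariski tangent space of codimension at
  most $2d+1$. By Theorem \ref{main3} the locus itself has codimension
  at least $(1-2/e)\,g-O(d)$.
\end{remark}

\begin{remark}
  It seems plausible that for large $d$ the curves with an involution
  form the largest component of the Hodge locus of plane curves. We do
  not prove this. The lower bound \eqref{sotto} is empty when $a'$ and
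  $w$ are both equal to $g/2$, so reaching the constant $1/2$ would
  require a further idea.
\end{remark}

\end{document}
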